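\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bN}{\mathbf N}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Nuc}{\mathbf{Nuc}^\infty}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\s}{\mathfrak s}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bo}{\mathrm b}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\cont}{\mathrm{cont}}
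\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title{The Chern character in complex bornological geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kelly and Mukherjee proved Nisnevich descent and a Grothendieck-Riemann-Roch Theorem for the \(K\)-theory of nuclear bornological modules on derived dagger analytic spaces. We compute this \(K\)-theory over the complex numbers, integrally and in all degrees. Their Chern character takes values in bornological negative cyclic homology, and it is the pullback of the Chern character of topological \(K\)-theory, compatibly with pushforward. For a complex manifold one obtains Deligne \(K\)-theory, which is the bornological form of the modified Hodge conjecture of Clausen and Scholze.
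\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{KM}, Kelly and Mukherjee attach to a quasi-compact, quasi-separated (qcqs) derived dagger analytic space \(X\) a rigid category \(\Nuc(X)\). Over \(\C\), it is glued from categories of modules in the rigidification \(\bD(\C)^\rig\) of the derived category of complete bornological vector spaces. A localising invariant \(E\) then gives an invariant \(E^\an(X)=E^\cont(\Nuc(X))\), by Efimov's extension \cite{Ef}. Their main theorems say that \(E^\an\) satisfies Nisnevich descent, and that the Chern character
\[\mathrm{ch}\colon K^\an(X)\to TC^{-,\an}(X)\]
commutes with pushforward. These theorems do not determine the source or the target of \(\mathrm{ch}\), even when \(X\) is a point.

In this article we determine both when the base is \(\C\). Write \(HH^\bo\), \(HC^{-,\bo}\) and \(HP^\bo\) for Hochschild, negative cyclic and periodic cyclic homology formed with the completed bornological tensor product over \(\C\). Write \(|X|\) for the Berkovich space of \(X\), which is its compact space of complex points. Our main result (Theorem \ref{thm:main}) is the following:

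\begin{theorem*}
Let \(X\) be a qcqs derived dagger analytic space over \(\C\). Then \(TC^{-,\an}(X)\simeq HC^{-,\bo}(X)\), and there is a natural pullback square of spectra
\[
\begin{tikzcd}
K^\an(X)\arrow{r}{\mathrm{ch}}\arrow{d}&HC^{-,\bo}(X)\arrow{d}\\
KU(|X|)\arrow{r}&HP^\bo(X).
\end{tikzcd}
\]
If \(f\colon X\to Y\) is a morphism of such spaces and \(f_*\) is strongly continuous, then pushforward along \(f\) is a morphism of these pullback squares.
\end{theorem*}

Strong continuity is the condition under which \(f_*\) acts on localising invariants. On the top rows, the last assertion is the Grothendieck-Riemann-Roch square of \cite{KM}. The space \(X\) need not be smooth, reduced, underived or proper. For manifolds, the square becomes explicit (Corollary \ref{cor:Deligne}):

\begin{theorem*}
The \(K\)-theory of nuclear modules on a complex manifold is its Deligne \(K\)-theory. In particular,
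\[
K_n^\an(\C)\cong
\begin{cases}
\C/(2\pi i)^p\Z& n=2p-1>0,\\
\Z& n\le 0\text{ even},\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem*}

To prove these results, we translate them into statements about abstract rings. Let \(\cK A\) be the ring of rapidly decreasing \(\N\times\N\)-matrices over an algebra \(A\). In Section \ref{sec:nuclear} we prove the following, whose first part answers a question left open in \cite[Section 6.3]{KM}:

\begin{theorem*}
The embedding \(\bD(\mathsf{Nuc}^\infty(\C))\to\bD(\C)^\rig\) is an equivalence. For an algebra \(A\) in \(\bD(\C)^\rig\) and a localising invariant \(E\), we have \(E^\cont(\Mod_A(\bD(\C)^\rig))\simeq E(\cK A)\).
\end{theorem*}

The ring \(\cK A\) carries no topology, and its topological Hochschild homology is algebraic Hochschild homology over \(\Q\). For the abstract field \(\C\), this would be the very large algebra \(\Omega^*_{\C/\Q}\). Sections \ref{sec:HH} and \ref{sec:inf} show that the bornology can nevertheless be recovered:

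\begin{theorem*}\leavevmode
\begin{enumerate}
\item For every algebra \(A\) in \(\bD(\C)^\rig\), we have \(THH(\cK A)\simeq HH^\bo(A)\).
\item On directed unions \(A\) of Banach algebras, the fibre of \(K(\cK A)\to TC^-(\cK A)\) is invariant under real analytic homotopies.
\end{enumerate}
\end{theorem*}

Neither part assumes commutativity, and the hypothesis in (2) cannot be dropped (Remark \ref{rem:sharp}). Unlike \cite{KM}, we treat only the base \(\C\).

\subsection*{Relation to condensed mathematics and to operator ideals}

Clausen and Scholze conjectured that the \(K\)-theory of nuclear \emph{gaseous} modules on a complex manifold is Deligne \(K\)-theory. This is their \emph{modified Hodge conjecture}; see \cite{Cl}, and \cite{CS1} for the surrounding theory. Partial computations from \cite{Cl} are used in \cite[Section 3.5]{Jin} to prove redshift, and the full statement is recorded there as a conjecture. As also recorded there, Clausen and Scholze describe nuclear gaseous modules as modules over an idempotent operator ideal, and they have a similar description of the rigidified category of Hilbert spaces. The idea behind Section \ref{sec:nuclear} is therefore theirs.

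The gaseous theory has quasi-exponential decay where the bornological theory has rapid decay, and we treat the two cases together. Granting Clausen and Scholze's description, compatibly with tensor products and algebras of holomorphic functions, the quasi-exponential case of Corollary \ref{cor:Deligne} is their conjecture. We neither use nor reprove that description.

The closest earlier theorem is due to Corti\~nas and Thom \cite{CT}, following Suslin and Wodzicki \cite{SW,Wo}. For algebras stabilised by a Fr\'echet operator ideal, they identify the difference between algebraic and topological \(K\)-theory with algebraic cyclic homology over \(\Q\). Section \ref{sec:square} follows their strategy. Their homotopy invariance theorem uses that the Schatten ideals are nilpotent modulo the given ideal, which fails for our ideals; the lack of such a theorem for \(\cK\) is noted in \cite{DM}. They also do not compute the algebraic cyclic homology in general. We claim no novelty for the comparison in non-positive degrees (Proposition \ref{prop:negative}).

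Several other ideas are borrowed. The use of digit expansions and of a telescoping swindle in Section \ref{sec:HH} is modelled on the computation of free solid and gaseous modules in \cite{CS2}. Related combinatorial rings of operators appear in \cite{Co3}. The operations in Section \ref{sec:inf} are an analytic version of the action of Witt vectors on \(NK\)-groups \cite{We}, built from Cuntz's quasi-homomorphisms \cite{CMR}.

\section{Nuclear modules and smoothing operators}\label{sec:nuclear}

We use the category \(\bD(\C)\) of \cite[Section 3]{KM}. It is compactly generated by the projective Banach spaces \(\ell^1(Z)\), and an undecorated \(\otimes\) denotes its tensor product. Nuclear spaces are flat, and tensoring with one of them is the usual completed tensor product. The functor \(\Gamma=\Hom(\C,-)\colon\bD(\C)\to\Mod_\Q\) is lax symmetric monoidal, \(t\)-exact and preserves colimits. Module categories and relative tensor products are derived.

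For a non-unital \(\Q\)-algebra \(I\), put \(I^+=\Q\oplus I\) and \(E(I)=\fib(E(I^+)\to E(\Q))\). The symbols \(HH\), \(HC\), \(HC^-\) and \(HP\) denote the algebraic theories over \(\Q\). On \(\Q\)-linear categories we have \(THH=HH\), \(TC^-=HC^-\) and \(TP=HP\). For an algebra \(A\) in \(\bD(\C)\), we define \(HH^\bo(A)\) by applying \(\Gamma\) to the cyclic bar construction formed in \(\bD(\C)\).

\subsection{Decay classes}

Throughout, \(\s\) is one of the following two classes of non-increasing functions \(\rho\colon\N\to\mathbb R_{>0}\):
\begin{itemize}
\item \emph{rapid decay}: \(\rho(n)=O(n^{-k})\) for every \(k\);
\item \emph{quasi-exponential decay}: \(\rho(n)=O(\exp(-n^\varepsilon))\) for some \(\varepsilon>0\).
\end{itemize}
Both classes contain the geometric sequences and are closed under square roots. Up to domination, they are also closed under multiplication by polynomials, under forming tail sums, and under the substitution \(n\mapsto\lfloor\sqrt n\rfloor\).

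For \(x\in\N^d\), let \(|x|\) be its largest coordinate. For a complete bornological space \(V\), let \(\s(\N^d,V)\) be the space of families \((v_x)\) such that \(\{v_x/\rho(|x|)\}\) is bounded for some \(\rho\in\s\). A set of families is bounded if this holds uniformly. The space \(S=\s(\N,\C)\) is a nuclear union of weighted \(\ell^1\)-spaces, and \(S^{\otimes d}\otimes V=\s(\N^d,V)\). The Cantor pairing \(\nu\colon\N^2\to\N\) satisfies
\[m+n\le\nu(m,n)\le(m+n+1)^2,\]
so it gives an isomorphism \(S\otimes S\cong S\).

\begin{definition}
Let \(\bN\subseteq\bD(\C)\) be the smallest stable subcategory that contains \(S\) and is closed under colimits. It contains \(\C\) and is closed under tensor products. Let \(\cK=S\otimes S\) with matrix multiplication. For an algebra \(A\), put \(\cK A=\Gamma(\cK\otimes A)\). Let \(R\) be the abstract ring \(\Q\oplus\cK\).
\end{definition}

For a complete bornological space \(V\), let \(V^\s\) be \(V\) with the complete bornology generated by the \emph{hulls} \(\{\sum a_nv_n:|a_n|\le1\}\) of the sequences \(v\in\s(\N,V)\). If \(A\) is an algebra, then so is \(A^\s\). We identify \(\rho\in\s\) with a diagonal matrix in \(\cK\). Every \(v\in\s(\N,V)\) has the form \(\rho v'\) with \(v'\in\s(\N,V)\). It follows that \(\s(\N,V^\s)=\s(\N,V)\) and that \(S^\s=S\).

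\begin{example}\label{ex:germs}
Let \(Z\) be a compact subset of an \(n\)-dimensional complex manifold, and \(\cO(Z)\) the algebra of germs of holomorphic functions along \(Z\). Then \(\cO(Z)^\s=\cO(Z)\). Indeed, given a neighbourhood \(U\) of \(Z\), cover \(Z\) by finitely many coordinate polydiscs whose doubles are relatively compact in \(U\), and let \(U'\) be their union. In the Bergman space of \(U\), the functions vanishing to order \(l\) at the centres have codimension \(O(l^n)\). On this subspace, restriction to \(U'\) has norm \(O(2^{-l})\). So the restriction map has quasi-exponentially decreasing singular values, and it maps the unit ball into a hull.
\end{example}

\subsection{Flatness}

\begin{lemma}\label{lem:factor}
Let \(V\) be a complete bornological space and \(v\in\s(\N,V)^k\). Then \(v=bv'\) with \(b\in M_k(\cK)\) and \(v'\in\s(\N,V)^k\), in such a way that every bounded scalar row vector \(a\) with \(av=0\) satisfies \(ab=0\).
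\end{lemma}

\begin{proof}
Write \(v=\rho^2v'\). Let \(L\subseteq(\ell^2)^k\) be the closed subspace of row vectors \(\xi\) with \(\xi\rho v'=0\), and let \(\xi\mapsto\xi p\) be the orthogonal projection onto \(L^\perp\). The rows of \(1-p\) lie in \(L\), so \(v=\rho p\rho v'\). Put \(b=\rho p\rho\). If \(av=0\), then \(a\rho\in L\), and hence \(ab=0\).
\end{proof}

\begin{corollary}\label{cor:flat}
The left \(R\)-module \(\s(\N,V)\) is flat. If \(N\) is a right \(R\)-module of matrices with bounded rows, then matrix multiplication is injective on \(N\otimes_R\s(\N,V)\). In particular,
\[\s(\N^d\times\N,\C)\otimes_R\s(\N,V)=\s(\N^d,V),\qquad
\Hom(\ell^1(Z),S)\otimes_R\s(\N,V)=\Hom(\ell^1(Z),V^\s).\]
\end{corollary}

\begin{proof}
Lemma \ref{lem:factor} verifies the equational criterion for flatness. If \(a\in N^k\) and \(av=0\), then \(a\otimes v=ab\otimes v'=0\). The two images are identified by writing \(v=\rho v'\), after using \(\nu\) to identify \(\N^d\) with \(\N\).
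\end{proof}

The ring \(R\) acts on columns in \(S\) from the left and on rows in \(S\) from the right. We get colimit-preserving functors
\[\Psi=\Gamma(S\otimes-)\colon\bD(\C)\to\Mod_R,\qquad\Phi=S\otimes_R-\colon\Mod_R\to\bN,\]
with \(\Psi\Phi=\cK\otimes_R-\). The pairing of rows with columns gives a natural map \(\epsilon\colon\Phi\Psi V\to V\). All of our statements have transposed versions for right modules.

\begin{proposition}\label{prop:counit}\leavevmode
\begin{enumerate}
\item The map \(\Psi\epsilon\colon\cK\otimes_R\Psi V\to\Psi V\) is an equivalence for all \(V\in\bD(\C)\).
\item The map \(\epsilon\) is an equivalence for \(V\in\bN\).
\item If \(V\) is a complete bornological space, then \(V^\s\in\bN\), and \(\Gamma(W\otimes V^\s)\simeq\Gamma(W\otimes V)\) for all \(W\in\bN\).
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds for Banach spaces by Corollary \ref{cor:flat}, and these generate \(\bD(\C)\). Testing against the compact generators \(\ell^1(Z)\), the same corollary shows that \(\Phi\Psi V=\Phi\Psi V^\s\to V^\s\) is an equivalence. So \(V^\s\in\bN\), and (2) holds for the generator \(S\). The last claim also reduces to \(W=S\), where it was noted above.
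\end{proof}

\subsection{The rigidification}

Let \(a_k(f)\) denote the distance from an operator \(f\) to the operators of rank less than \(k\).

\begin{theorem}\label{thm:rig}
For rapid decay, \(\bN=\bD(\C)^\rig\). Consequently, the embedding \(\bD(\mathsf{Nuc}^\infty(\C))\to\bD(\C)^\rig\) of \cite[Section 6.3]{KM} is an equivalence.
\end{theorem}

\begin{proof}
By \cite[Sections 6.1 and 6.2]{KM}, the objects of \(\bD(\C)^\rig\) are the filtered colimits of \(\Q\)-basic nuclear objects. The latter are the colimits of \(\Q\)-indexed diagrams of bounded complexes of projective Banach spaces, with trace-class transition maps. Each trace-class map between such complexes is represented by a chain map with nuclear components.

The space \(S\) is the filtered union, over \(\rho\le1\), of the \(\Q\)-basic nuclear spaces \(\bigcup_{t\in\Q_{>0}}\rho^t\ell^1\). So \(\bN\subseteq\bD(\C)^\rig\). For the converse, we pass to the cofibre of \(\epsilon\), and so must show that an object \(M\in\bD(\C)^\rig\) with \(\Psi M=0\) vanishes. Every map \(S\to M\) factors through \(\Phi\Psi M=0\). After shifting \(M\), it therefore suffices to factor every map \(P=\ell^1(Z)\to M\) through \(S\).

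Such a map factors as \(P\to M_0\to M_1\to M_2\to M\), where each of the two middle maps is a composite of arbitrarily many trace-class maps between complexes as above. A nuclear operator factors through \(\ell^2\). Hence a product of \(2n+1\) nuclear operators factors through a product of \(n\) trace-class operators on \(\ell^2\), and has \(a_k=O(k^{-n})\). In particular, \(P\to M_1\) factors through a compact operator \(\kappa\colon\mathcal H\to Z_0(M_1)\) into the cycles, where \(\mathcal H\) is the closure of the image of \(P\) in a copy of \(\ell^2\). Likewise, \(\mathcal H\to M_2\) is represented for every \(n\ge1\) by an operator \(f_n\colon\mathcal H\to Z_0(M_2)\) with \(a_k(f_n)=O(k^{-n})\), and \(f_n-f_{n+1}=dh_n\kappa\) for bounded operators \(h_n\).

We now correct these representatives by finite rank operators. Let \(q_n\) be the orthogonal projection that kills a long initial segment of a fixed orthonormal basis of \(\mathcal H\), and put \(\delta_n=(f_n-f_{n+1})q_n\). By compactness, \(\|h_n\kappa q_n\|\) and \(\|\delta_n\|\) can be made arbitrarily small. Since \(a_k(\delta_n)\le\min(\|\delta_n\|,a_k(f_n-f_{n+1}))\), we may arrange that
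\[\|h_n\kappa q_n\|\le2^{-n},\qquad a_k(\delta_n)\le2^{-n^2}k^{1-n}\quad\text{for all }k.\]
Then \(f=f_1-\sum_n\delta_n\) is homotopic to \(f_1\). For each \(N\), it differs from \(f_N-\sum_{n\ge N}\delta_n\) by a finite rank operator, and
\[a_k\Bigl(\sum_{n\ge N}\delta_n\Bigr)\le\sum_{n\ge N}a_{\lceil k2^{-n}\rceil}(\delta_n)\le\sum_{n\ge N}2^{-n^2}(k2^{-n})^{1-N}=O(k^{1-N}).\]
So \(a_k(f)\) decreases rapidly. Choose an orthonormal basis \((e_k)\) such that, for every \(j\), the vectors with \(k\ge2^{j+2}\) are killed by a nearly optimal approximation to \(f\) of rank less than \(2^j\). Then \(f(e_k)=\rho(k)v_k\) with \(\rho\in\s\) and \((v_k)\) bounded. Thus \(f\) factors through \(\rho\colon\mathcal H\to S\).

The last claim follows because the embedding preserves colimits and has \(S\) in its image.
\end{proof}

\subsection{Localising invariants}

\begin{proposition}\label{prop:Morita}
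Let \(A\) be a unital algebra in \(\bN\), and put \(I=\cK A\). Then \(\Q\otimes_{I^+}I=0\), and \(\Mod_A(\bN)\) is naturally equivalent to the kernel of \(\Q\otimes_{I^+}-\colon\Mod_{I^+}\to\Mod_\Q\). Hence, for every localising invariant \(E\), there is a natural equivalence
\[E^\cont(\Mod_A(\bN))\simeq E(\cK A).\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:counit}(1) and its transpose, \(\Q\otimes_R\cK=0\) and \(I\otimes_R\cK\simeq I\). So \(I\simeq I^+\otimes_R\cK\) as left \(I^+\)-modules, which gives the first claim.

Put \(\Psi_A=\Gamma(S\otimes-)\colon\Mod_A(\bN)\to\Mod_{I^+}\) and \(\Phi_A=(A\otimes S)\otimes_{I^+}-\). As before, \(\Psi_A\Phi_A=I\otimes_{I^+}-\), and the pairing gives a map \(\Phi_A\Psi_A\to\mathrm{id}\). On the generator \(A\otimes S\), this map is
\[(A\otimes S)\otimes_{I^+}I\simeq A\otimes(S\otimes_R\cK)\simeq A\otimes S,\]
so it is an equivalence. Hence \(\Phi_A\) and \(\Psi_A\) identify \(\Mod_A(\bN)\) with the category of modules \(M\) for which \(I\otimes_{I^+}M\to M\) is an equivalence. This is the stated kernel. The functors \(\Phi_A\) commute with base change in \(A\). Finally, the first claim says that \(\Mod_{I^+}\to\Mod_\Q\) is a localisation, and we apply \(E^\cont\).
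\end{proof}

\begin{remark}\label{rem:ideal}
Let \(\mathcal B\) be the ring of bounded operators on \(\ell^2\), and \(J\) the ideal of operators whose singular values are dominated by an element of \(\s\). Define \(\Phi'\) and \(\Psi'\) as above, with \(((\ell^2)^\s,\mathcal B)\) in place of \((S,R)\). Then \(\Psi'S=\bigcup_\rho\mathcal B\rho\) is a union of free modules, so \(\Phi'\Psi'S=\bigcup_\rho(\ell^2)^\s\rho=S\). Corollary \ref{cor:flat} gives \(\Psi'\Phi'=J\otimes_{\mathcal B}-\). So \(\bN\) is also the kernel of \(\Mod_{\mathcal B}\to\Mod_{\mathcal B/J}\), and \(K(\cK)\simeq K(\mathcal B,J)\).
\end{remark}

\section{Topological Hochschild homology of nuclear modules}\label{sec:HH}

In this section, we construct a flat resolution of the \(R\)-bimodule \(\cK\) and use it to compute Hochschild homology. Bimodules are taken over \(\Q\), and \(R^e=R\otimes_\Q R^{\mathrm{op}}\).

\subsection{Towers}

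A \emph{tower} is a sequence of \(\Q\)-vector spaces \(L_d\), for \(d\ge1\), with commuting endomorphisms \(t_1,\dots,t_d\) and equivariant maps \(\iota\colon L_d\to L_{d+1}\). Here \emph{equivariant} means commuting with \(t_1,\dots,t_d\). Let \(\Kos(L_d)=\Lambda^\bullet\Q^d\otimes_\Q L_d\) be the Koszul complex of \(1-t_1,\dots,1-t_d\). An equivariant map \(L_d\to L_{d+1}\) induces a map of Koszul complexes.

\begin{lemma}\label{lem:swindle}
Let \(\iota',h\colon L_d\to L_{d+1}\) be equivariant maps with \(\iota-\iota'=(1-t_{d+1})h\). Then \(\iota\) and \(\iota'\) induce homotopic maps of Koszul complexes.
\end{lemma}

\begin{proof}
A homotopy is \(\omega\otimes l\mapsto(e_{d+1}\wedge\omega)\otimes h(l)\).
\end{proof}

On functions of a variable \(x\in\N^d\), we let \((t_if)(x)=f(x-e_i)\), read as zero if \(x_i=0\). The map \(\iota\) is extension by zero along \(x\mapsto(x,0)\). We write points of \(\N^{d+1}\) as \((x,a)\). Consider the following spaces:
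\begin{itemize}
\item \(D_d\) is the ring of functions \(\N^d\to\Q(i)\) with finitely many values;
\item \(P_d\) is the space of functions \(p\colon\N\times\N^d\to\C\) such that \(|p(m,x)|\le\rho(m)(1+|x|)^N\) for some \(\rho\in\s\) and some \(N\);
\item \(Q_d=\s(\N^d\times\N,\C)\).
\end{itemize}
The ring \(D_d\) is a directed union of separable \(\Q\)-algebras, so all its modules are flat. The \(R\)-bimodules \(P_d\otimes_{D_d}Q_d\) form a tower, with \(t_i\) and \(\iota\) acting on both factors. Matrix multiplication \(P_d\otimes_{D_d}Q_d\to\cK\) is surjective and invariant under \(t_i\) and \(\iota\).

\subsection{A flat resolution}

Call a non-decreasing function \(r\colon\N\to\N_{\ge1}\) a \emph{radius} if \(\log r(j)=o(j)\) in the rapid case, and if \(r\) has polynomial growth in the quasi-exponential case. We use two elementary facts.
\begin{itemize}
\item[(R1)] For each \(\rho\in\s\), there is a radius \(r\) such that \(2^{-j}\le\rho(n)\) implies \(n\le r(j)\). For each radius \(r\), there is a \(\rho\in\s\) for which the converse implication holds.
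\item[(R2)] If \(r\) is a radius, then any polynomial in \(j\) and \(r(j)\) is dominated by a radius. So is \(\sum_{l\ge j}2^{j-l}r(l)\), which is at most \(2r(2j)+O(1)\).
\end{itemize}

\begin{proposition}\label{prop:resolution}
The complex \(\varinjlim_d\Kos(P_d\otimes_{D_d}Q_d)\) is a flat resolution of \(\cK\) over \(R^e\).
\end{proposition}

\begin{proof}
By Corollary \ref{cor:flat}, \(P_d\) is a flat left module and \(Q_d\) is a flat right module. So \(P_d\otimes_\Q Q_d\) is flat over \(R^e\). The tensor product over a separable subalgebra of \(D_d\) is a direct summand of it. Passing to the union proves flatness. We prove exactness in four steps.

\emph{Step 1: binary expansions.} Let \(Y_d\) be the space of functions \(y(x,n,j)\) on \(\N^d\times\N\times\N\) that take finitely many values, all in \(\Q(i)\), and satisfy
\begin{equation}\label{eq:support}
y(x,n,j)=0\quad\text{unless }|x|\le r(j)\text{ and }n\le r(j)
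\end{equation}
for some radius \(r\). Put \((\theta y)_j=y_j-2y_{j-1}\), with \(y_{-1}=0\), and \(\pi y=\sum_j2^{-j}y_j\). We claim that
\begin{equation}\label{eq:digits}
0\to Y_d\xrightarrow{\theta}Y_d\xrightarrow{\pi}Q_d\to0
\end{equation}
is exact. By (R1), \(\pi\) takes values in \(Q_d\). For surjectivity, divide by an integer so that the given function is smaller than \(1\), and take signed binary expansions of its real and imaginary parts. These satisfy \eqref{eq:support} by (R1). Clearly \(\theta\) is injective and \(\pi\theta=0\). If \(\pi y=0\), then \(y=\theta c\), where
\begin{equation}\label{eq:carry}
c_j=\sum_{l\le j}2^{j-l}y_l=-\sum_{l>j}2^{j-l}y_l.
\end{equation}
The first formula shows that \(c\) satisfies \eqref{eq:support} and has bounded denominators. The second shows that \(c\) is bounded. So \(c\in Y_d\).

\emph{Step 2: a comparison complex.} Let \(F_d\) be the space of complex functions \(f(m,x,n,j)\) that satisfy the support condition \eqref{eq:support} and a bound
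\[|f(m,x,n,j)|\le\rho(m)(1+|x|+n+j)^N.\]
Let \(W\) be the space of functions \(w(m,n,j)\) such that, for some \(\rho\) and some radius \(r\), we have \(|w|\le\rho(m)r(j)\), and \(w=0\) for \(n>r(j)\). By (R2), summation over \(x\) is a map \(\sigma\colon F_d\to W\). It is surjective, since we can spread \(w(m,n,j)\) evenly over \(r(j)\) points. We claim that \(\sigma\colon\Kos(F_d)\to W\) is a quasi-isomorphism.

For fixed \((m,n,j)\), an element of \(\Kos(F_d)\) is a cellular chain on the cube \([0,b]^d\), where \(b=r(j)+1\). For \(d=1\), send a \(0\)-chain \(c\) to the \(1\)-chain with coefficient \(\sum_{x'\le x}c(x')\) on \([x,x+1]\), for \(x<b\). This is a homotopy between the identity and \(c\mapsto(\sum c)\delta_b\). The tensor product homotopy contracts \([0,b]^d\) to the corner \((b,\dots,b)\). Its output at a cell based at \(x\) is a signed sum of distinct input coefficients, at cells based at points \(x'\le x\). It therefore preserves the defining bound of \(F_d\), with \(N+d\) in place of \(N\), whatever the value of \(b\). So every cycle in the kernel of \(\sigma\) is a boundary.

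\emph{Step 3: the swindle.} Multiplication gives an equivariant map
\[\mu\colon P_d\otimes_{D_d}Y_d\to F_d,\qquad\mu(p\otimes y)=p(m,x)y(x,n,j).\]
In the other direction, suppose that \(f\in F_d\) satisfies \eqref{eq:support} for \(r\). Put \(\hat f(m,x,a)=f(m,x,\nu^{-1}(a))\). Let \(\chi_r(x,a,n,j)\) be the indicator function of the set where \(a=\nu(n,j)\) and \(|x|,n\le r(j)\). By the bounds on \(\nu\) and by (R2), we have \(\hat f\in P_{d+1}\) and \(\chi_r\in Y_{d+1}\). Define
\[\beta\colon F_d\to P_{d+1}\otimes_{D_{d+1}}Y_{d+1},\qquad\beta(f)=\hat f\otimes\chi_r.\]
The indicator function of the support of \(\hat f\) lies in \(D_{d+1}\), so only the restriction of \(\chi_r\) to that support matters. Hence \(\beta\) is independent of \(r\), linear and equivariant. Also \(\sigma\mu\beta=\sigma\).

Let \(\tilde p(m,x,a)=p(m,x)\). The function \((x,a)\mapsto y(x,\nu^{-1}(a))\) lies in \(D_{d+1}\). Moving it across the tensor product gives
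\[\beta\mu(p\otimes y)=\tilde p\otimes y\,1_{a=\nu(n,j)},\qquad\text{while}\qquad\iota(p\otimes y)=\tilde p\otimes y\,1_{a=0}.\]
The equivariant map \(h(p\otimes y)=\tilde p\otimes y\,1_{a<\nu(n,j)}\) thus satisfies \(\iota-\beta\mu=(1-t_{d+1})h\). By Lemma \ref{lem:swindle}, the transition maps on Koszul homology factor through \(H_*\Kos(F_d)=W\). It follows that
\[\sigma\mu\colon\varinjlim_d\Kos(P_d\otimes_{D_d}Y_d)\to W\]
is a quasi-isomorphism.

\emph{Step 4: conclusion.} The map \(\sigma\mu\) commutes with \(\theta\), and \(\pi\sigma\mu(p\otimes y)\) is the matrix product of \(p\) and \(\pi y\). In particular \(\pi\) maps \(W\) onto \(\cK\). The sequence
\[0\to W\xrightarrow{\theta}W\xrightarrow{\pi}\cK\to0\]
is exact, by \eqref{eq:carry} and (R2). Comparing it with the tensor product of \eqref{eq:digits} and \(P_d\) finishes the proof.
\end{proof}

\subsection{The trace}

As a module over \(\C\oplus\cK\) in \(\bD(\C)\), the space \(S\) is the summand of the free module cut out by the matrix unit \(e_{00}\). So the trace identifies \(HH^\bo(\C\oplus\cK,\cK\otimes V)\) with \(\Gamma V\). The lax monoidal structure of \(\Gamma\) then gives a natural map
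\[\mathrm{tr}\colon HH(R,\Gamma(\cK\otimes V))\to\Gamma V.\]

\begin{proposition}\label{prop:trace}
The map \(\mathrm{tr}\) is an equivalence for all \(V\in\bN\).
\end{proposition}

\begin{proof}
Both sides preserve colimits, so we may take \(V=S\). Put \(M=\Gamma(\cK\otimes S)\). As \(\Q\otimes_RM=0\), we have \(HH(R,M)=\cK\otimes_{R^e}M\). By Proposition \ref{prop:resolution}, this is
\[\varinjlim_d\Kos(M_d/[D_d,M_d]),\qquad M_d=Q_d\otimes_RM\otimes_RP_d.\]
By Corollary \ref{cor:flat}, \(M_d\) is the space of functions \(k(x,x',l)\) on \(\N^d\times\N^d\times\N\) with
\[|k(x,x',l)|\le\rho(|x|)\rho(l)(1+|x'|)^N\]
for some \(\rho\) and \(N\). The maps \(t_i\) and \(\iota\) act on \(x\) and \(x'\) simultaneously. The tower \(M_d\) is the direct sum of its parts supported on \(x=x'\) and on \(x\ne x'\), and \([D_d,M_d]\) lies in the second part.

The diagonal part is \(S^{\otimes d}\otimes S\). The sequence \(0\to S\xrightarrow{1-t}S\xrightarrow{\sum}\C\to0\) is exact and is split by tail sums. So the Koszul complex of the diagonal part is quasi-isomorphic to \(S\), via the trace.

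It remains to show that the off-diagonal part does not contribute. For \(k\) in this part, put
\[(hk)((x,a),(x',a'),l)=\begin{cases}k(x,x',l)&a=a'\text{ and }x\equiv x'\bmod2^a,\\0&\text{otherwise.}\end{cases}\]
On the support of \(hk\) we have \(2^a\le(1+|x|)(1+|x'|)\), because \(x\neq x'\). Hence
\[|hk|\le2^{-a}(1+|x|)\rho(|x|)\rho(l)(1+|x'|)^{N+1},\]
and \(hk\in M_{d+1}\). The map \(h\) is equivariant and \(D_d\)-bilinear. The function \(\iota k-(1-t_{d+1})hk\) is supported where \(a=a'\ge1\) and where \(x\) and \(x'\) are congruent modulo \(2^{a-1}\) but not modulo \(2^a\). Give the point \((x,a)\), for \(a\ge1\), the colour \(\lfloor x/2^{a-1}\rfloor\bmod2\in\{0,1\}^d\). Our function is then supported on pairs of points of different colours. There are finitely many colours and their indicator functions lie in \(D_{d+1}\), so the function belongs to \([D_{d+1},M_{d+1}]\). By Lemma \ref{lem:swindle}, the transition maps vanish on the homology of the off-diagonal part.
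\end{proof}

\begin{theorem}\label{thm:HH}
For a unital algebra \(A\) in \(\bN\), there are natural \(S^1\)-equivariant equivalences
\[THH^\cont(\Mod_A(\bN))\simeq HH(\cK A)\simeq HH^\bo(A).\]
\end{theorem}

\begin{proof}
The first equivalence is Proposition \ref{prop:Morita}. Put \(I=\cK A\) and \(B=\C\oplus(\cK\otimes A)\). The lax symmetric monoidal structure of \(\Gamma\) and the corner embedding give natural equivariant maps
\[HH(I)\to HH^\bo(\cK\otimes A)\leftarrow HH^\bo(A).\]
For \(e=e_{00}\otimes1\), we have \(eBe=A\) and \(\cK\otimes A=Be\otimes_AeB\). In particular \(\C\otimes_B(\cK\otimes A)=0\). So the middle term is \(HH^\bo(B,Be\otimes_AeB)\simeq HH^\bo(A)\), and the right-hand map is an equivalence.

Similarly, \(HH(I)=HH(I^+,I)\) because \(\Q\otimes_{I^+}I=0\). The bar resolution of \(I^+\) relative to \(R\) presents this as the realisation of
\[[n]\mapsto HH\bigl(R,I\otimes_R(I^+)^{\otimes_Rn}\bigr)\simeq HH\bigl(R,I^{\otimes_R(n+1)}\bigr)\simeq HH\bigl(R,\Gamma(\cK\otimes A^{\otimes(n+1)})\bigr).\]
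The first equivalence uses \(I\otimes_R\Q=0\). The second follows from Proposition \ref{prop:counit}(2), since
\[\Gamma(\cK\otimes V)\otimes_R\Gamma(\cK\otimes V')=\Gamma(S\otimes V\otimes\Phi\Psi(V'\otimes S)).\]
The bar resolution of \(B\) relative to \(\C\oplus\cK\) gives the corresponding presentation of \(HH^\bo(\cK\otimes A)\). In simplicial degree \(n\), the comparison map is \(\mathrm{tr}\) for \(V=A^{\otimes(n+1)}\). We conclude by Proposition \ref{prop:trace}.
\end{proof}

\section{Homotopy invariance of infinitesimal \texorpdfstring{\(K\)}{K}-theory}\label{sec:inf}

A complete bornological algebra, not necessarily unital, is \emph{locally multiplicative} if it is a directed union of Banach algebras and carries the colimit bornology. Examples are dagger affinoid algebras and the algebras \(\cO(Z)\). We write tensor products of algebras by juxtaposition. If \(A\) is locally multiplicative, then so is the algebra \(A\cO(Z)\) of \(A\)-valued germs. Let \(\cO_r\) be the algebra of germs along the closed disc of radius \(r\ge0\), and put \(A\{z\}=A\cO_0\).

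A functor \(F\) from locally multiplicative algebras to spectra is \emph{homotopy invariant} if \(\ev_0,\ev_1\colon A\cO([0,1])\to A\) agree on \(\pi_*F\) for all \(A\). In that case the linear contraction shows that \(F(A)\simeq F(A\cO(Z))\) for every non-empty compact convex set \(Z\subset\C^n\).

\subsection{Preliminaries}

Let \(\Kinf=\fib(K\to HC^-)\). We use the following known results.
\begin{itemize}
\item On connective \(\Q\)-algebras, \(\Kinf\) and \(HP\) depend only on \(\pi_0\). They are invariant under nilpotent extensions, and they send every extension of non-unital \(\Q\)-algebras to a fibre sequence \cite{G1,G2,CQ,Co1,LT}. The groups \(K_n\) satisfy excision for \(n\le0\).
\item Consequently, on non-unital algebras these functors are \(M_2\)-stable, and conjugation by an invertible multiplier acts trivially on their homotopy groups \cite[Section 2.2]{Co2}.
\item The periodic topological \(K\)-theory of a Banach algebra \(A\) is modelled by \(\Ktop(A)=KH(A\widehat\otimes\mathcal L^1)\), where \(\mathcal L^1\) is the trace class \cite{CT}. We use this formula for all complete bornological algebras, taking the colimit over Banach subspaces inside \(KH\). It is excisive for linearly split extensions. The natural map \(K\to\Ktop\) is bijective on \(\pi_0\) for Banach algebras, and hence for locally multiplicative ones.
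\end{itemize}
The corner embedding \(\cK A\to\cK\cK A\) is isomorphic to \(\cK A\to M_2(\cK A)\), as one sees by using \(\nu\) to enumerate \(\N\times\N_{\ge1}\). So all these functors invert it.

For any complete bornological algebra \(A\), we put
\[G(A)=\Kinf(\cK A),\qquad G_*(A)=\pi_*G(A).\]

\begin{lemma}\label{lem:HP}
The functor \(A\mapsto HP(\cK A)\) is homotopy invariant. If \(A\) is locally multiplicative and a compact convex set \(Z\) is the intersection of a decreasing sequence of compact convex neighbourhoods \(Z_k\), then \(G(A\cO(Z))\simeq\varinjlim_kG(A\cO(Z_k))\).
\end{lemma}

\begin{proof}
By excision, we may assume that \(A\) is unital. By Proposition \ref{prop:counit}(3) and Example \ref{ex:germs}, replacing \(A\) by \(A^\s\) changes neither of the rings \(\cK A\) and \(\cK A\cO([0,1])\). By Theorem \ref{thm:HH}, the first claim now follows from the smooth homotopy invariance of bornological periodic cyclic homology \cite[Chapter 4]{Me}. For the second claim, \(K\) and \(HC\) preserve filtered colimits, and \(HP\) takes the same value on all the algebras involved. Now use the fibre sequence \(\Sigma HC\to HC^-\to HP\).
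\end{proof}

\begin{proposition}\label{prop:negative}
If \(A\) is locally multiplicative, then \(\Ktop(\cK A)\simeq\Ktop(A)\), and \(K_n(\cK A)\to\Ktop_n(A)\) is bijective for \(n\le0\).
\end{proposition}

\begin{proof}
For a Banach subalgebra \(A_0\) and \(\rho\in\s\), consider the matrices over \(A_0\) with \(\|k_{ij}\|/(\rho(i)\rho(j))\to0\). They form a Banach algebra in which \(\bigcup_nM_n(A_0)\) is dense, and which therefore has the same topological \(K\)-theory as \(A_0\). The union of these algebras is \(\cK A\). This proves the first claim and the case \(n=0\).

Let \(n<0\), and let \(E\) be \(K\) or \(\Ktop\). Consider the product with the class of \(z\), followed by the boundary map of the Toeplitz extension of \(\cO(S^1)\) by \(\cK\):
\begin{equation}\label{eq:Bass}
E_n(\cK A)\xrightarrow{\cup z}E_{n+1}(\cK A\cO(S^1))\xrightarrow{\partial}E_n(\cK\cK A)\cong E_n(\cK A).
\end{equation}
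The algebraic Toeplitz extension of \(\Q[z^{\pm1}]\) by \(M_\infty(\Q)\) maps to this extension, and \(z\) has index \(\pm1\). So the composite is \(\pm\mathrm{id}\). The comparison map for \((A,n)\) is thus a retract of the one for \((A\cO(S^1),n+1)\), and we conclude by descending induction.
\end{proof}

\subsection{Witt vector operations}

Let \(A\) be locally multiplicative. Let \(C\) be a finite, possibly empty, tensor product of algebras of the form \(\cO_s\). For \(r>0\), call a sequence \(c=(c_k)_{k\ge1}\) in \(C\) \emph{\(r\)-small} if \((\lambda^{-k}c_k)\) is bounded for some \(0<\lambda<r\). Call it \emph{\(0\)-small} if it is \(r\)-small for all \(r>0\). Let \(\eta_z\) denote the substitution \(z\mapsto z/2\), and likewise for other variables.

\begin{proposition}\label{prop:Witt}
For \(r\ge0\) and an \(r\)-small sequence \(c\), there is a homomorphism \(\langle c\rangle\colon G_*(A\cO_r)\to G_*(AC)\), natural in \(A\) and \(C\), such that
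\begin{enumerate}
\item \(\langle c+c'\rangle=\langle c\rangle+\langle c'\rangle\);
\item \(\langle(a^k)\rangle=\ev_a-\ev_0\), if \(a\in C\) and \((a^k)\) is \(r\)-small;
\item \(\langle c\rangle\eta_z=\langle(2^{-k}c_k)\rangle\).
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that \(r>0\). After rescaling, \(r=1\). Put
\[f(w)=\exp\Bigl(-\sum_kc_kw^k/k\Bigr)=\sum_kf_kw^k.\]
The coefficients of \(f\) and \(f^{-1}\) decrease geometrically in a Banach subalgebra of \(C\). So the upper triangular Toeplitz matrix \(U_f=(f_{j-i})_{ij}\) is an invertible multiplier of \(\cK AC\). For \(g\in AC\cO_1\), let \(T_g=(g_{i-j})_{ij}\) be its lower triangular Toeplitz matrix. The matrices \(T_g+k\) with \(k\in\cK AC\) form a split extension \(\mathcal T\) of \(AC\cO_1\) by \(\cK AC\). We have
\begin{equation}\label{eq:Hankel}
[U_f,T_g]_{ij}=\sum_{k\ge1}g_{i+k}f_{j+k},
\end{equation}
so this commutator lies in \(\cK AC\). Thus \(\alpha_f(g)=U_f^{-1}T_gU_f\) defines a homomorphism \(A\cO_1\to\mathcal T\) that agrees with \(\alpha_1\) modulo the ideal. By split exactness, we may define
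\[\langle c\rangle=G_*(\alpha_f)-G_*(\alpha_1)\colon G_*(A\cO_1)\to G_*(\cK AC)\cong G_*(AC).\]
This is natural in \(A\) and \(C\).

(1) The sum \(c+c'\) corresponds to the product \(ff'\). Conjugation by \(U_{f'}\) takes the pair \((\alpha_f,\alpha_1)\) to \((\alpha_{ff'},\alpha_{f'})\), and acts trivially on \(G_*(\cK AC)\). Hence \(\langle c\rangle=\langle c+c'\rangle-\langle c'\rangle\).

(2) Here \(f=1-aw\), so \(U_fT_z=T_z-a\) commutes with \(T_g\). Hence \(\alpha_f(g)T_z=T_gT_z\), which means that \(\alpha_f(g)-T_g\) is supported in the zeroth column. The zeroth row of \(U_f^{-1}\) is \((1,a,a^2,\dots)\), so \(\alpha_f(g)_{00}=g(a)\). Thus \(\alpha_f\) and \(\alpha_1\) take values in the subextension of \(\mathcal T\) whose ideal is \((\cK AC)e_{00}\). On this subextension, the \((0,0)\)-entry is a homomorphism to \(AC\). Its restriction to the ideal has square-zero kernel and is split by the corner embedding. So by nilinvariance, \(\langle c\rangle\) may be computed on \((0,0)\)-entries, which gives \(\ev_a-\ev_0\).

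(3) Put \(f'(w)=f(w/2)\), \(g'=\eta_zg\) and \(\delta=\mathrm{diag}(2^{-i})\). Then \(\delta T_g=T_{g'}\delta\) and \(\delta U_{f'}=U_f\delta\). The matrices \(T_g+p\delta\) with \(p\in\cK AC\) form a split extension \(\mathcal T'\), with the bornology defined by \(g\) and \(p\). By \eqref{eq:Hankel}, \(\alpha_{f'}\) takes values in \(\mathcal T'\). There are two homomorphisms \(\mathcal T'\to\mathcal T\), namely the inclusion and \(T_g+p\delta\mapsto T_{g'}+\delta p\). The second takes \((\alpha_{f'},\alpha_1)\) to \((\alpha_f\eta_z,\alpha_1\eta_z)\). So it suffices to show that the two induce the same map on \(G_*\) of the ideals. The homomorphisms
\[p\delta\mapsto\begin{pmatrix}p\delta&p\\0&0\end{pmatrix},\qquad p\delta\mapsto\begin{pmatrix}0&p\\0&\delta p\end{pmatrix}\]
are conjugate by \(\left(\begin{smallmatrix}1&0\\\delta&1\end{smallmatrix}\right)\). By nilinvariance, a homomorphism into upper triangular matrices induces the same map as its diagonal part. The claim follows by \(M_2\)-stability.

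Finally, (3) says that the operations are compatible with the restrictions \(\cO_r\to\cO_{r/2}\). By Lemma \ref{lem:HP}, we may pass to the colimit over \(r=2^{-n}\), which gives the case \(r=0\).
\end{proof}

\subsection{Rigidity}

Fix a locally multiplicative algebra \(B\). For a finite-dimensional vector space \(V\), let \(B\{V\}\) be the algebra of \(B\)-valued germs at the origin of the dual space. Put
\[\tilde G(V)=\fib(G(B\{V\})\to G(B)).\]
This is a covariant functor of \(V\). The scalar \(1/2\) induces a natural endomorphism \(\eta\) of it. We will show that \(1-2\eta\) is invertible, beginning with the cross effects.

\begin{lemma}\label{lem:cross}
Let \(u=(u_1,\dots,u_n)\). Let \(X\subseteq G_*(B\{z,u\})\) be the subgroup of classes that are killed by \(z\mapsto0\) and by \(u\mapsto0\). Then \(1-2\eta\) is bijective on \(X\).
\end{lemma}

\begin{proof}
We use Witt vectors to sum the geometric series \(\sum_m(2\eta)^m\). Let \(q\) be the variable of \(\cO_2\). The sequence \(c_k=q^{k-1}z^k\) in \(\cO_2\{z\}\) is \(0\)-small. Let \(\Theta\) be the composite
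\[G_*(B\{u\}\{z\})\xrightarrow{\langle c\rangle}G_*(B\{z,u\}\cO_2)\xrightarrow{u\mapsto qu}G_*(B\{z,u\}\cO_2).\]
By naturality and Proposition \ref{prop:Witt}(2), on \(X\) we have \(\ev_{q=1}\Theta=\mathrm{id}\) and \(\ev_{q=0}\Theta=0\). By naturality and (3), both \(\eta\Theta\) and \(\Theta\eta\) equal \(\langle(2^{-k}c_k)\rangle\) followed by \(u\mapsto qu/2\). Likewise, \(\eta_q\Theta\) equals \(\langle(2^{1-k}c_k)\rangle\) followed by \(u\mapsto qu/2\). So (1) gives
\[\eta_q\Theta=2\eta\Theta=2\Theta\eta.\]
Now consider the operation
\[\tau=\bigl\langle\bigl((1-2^{-k})^{-1}\bigr)\bigr\rangle\colon G_*(B\{z,u\}\cO_2)\to G_*(B\{z,u\})\]
in the variable \(q\). By Proposition \ref{prop:Witt}, it satisfies \(\tau-\tau\eta_q=\langle(1)\rangle=\ev_{q=1}-\ev_{q=0}\). By naturality, \(\tau\Theta\) preserves \(X\) and commutes with \(\eta\). On \(X\), we obtain
\[\tau\Theta(1-2\eta)=(\tau-\tau\eta_q)\Theta=\mathrm{id}.\qedhere\]
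\end{proof}

Let \(V_\bullet\) be the reduced \(\C\)-linearisation of the simplicial circle \(\Delta^1/\partial\Delta^1\), so that \(V_n=\C^n\).

\begin{lemma}\label{lem:bar}
The realisation of \(\tilde G(V_\bullet)\) is zero.
\end{lemma}

\begin{proof}
Put \(R_\bullet=(\cK B\{V_\bullet\})^+\). Then \(\pi_0|R_\bullet|=R_0\), so \(\Kinf(|R_\bullet|)\simeq\Kinf(R_0)\). It therefore suffices to show that \(K\), \(HC\) and \(HP\) commute with this realisation. This always holds for \(HC\). The functor \(HP\) takes the same value on every \(R_n\), by Lemma \ref{lem:HP}, and also on \(|R_\bullet|\). The same is true of the groups \(K_i\) with \(i\le0\), by Proposition \ref{prop:negative}.

For the positive \(K\)-groups, we observe that the kernel of \(R_n\to R_0\) lies in the Jacobson radical. Indeed, let \(k\) be an element of the kernel. On a small enough polydisc, it satisfies \(\|k_{ij}\|\le\rho(i)\rho(j)\) with \(\sum\rho(i)^2<1\), in the supremum norm for some Banach subalgebra of \(B\). The series \(\sum_{m\ge1}k^m\) then converges in \(\cK B\{V_n\}\).

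So a matrix over \(R_n\) is invertible precisely when its image over \(R_0\) is. This means that \(|BGL(R_\bullet)|\simeq BGL(|R_\bullet|)\). Therefore \(|BGL(R_\bullet)^+|\to BGL(|R_\bullet|)^+\) is a homology isomorphism of connected infinite loop spaces, and hence an equivalence.
\end{proof}

\begin{theorem}\label{thm:homotopy}
For every locally multiplicative algebra \(A\), we have \(G(A)\simeq G(A\{z\})\). Moreover, \(G\) is homotopy invariant.
\end{theorem}

\begin{proof}
Let \(\bar G\) be the cofibre of \(1-2\eta\) on \(\tilde G\). By Lemma \ref{lem:cross} and induction on the dimension, \(\bar G\) preserves finite direct sums. So \(|\bar G(V_\bullet)|\simeq\Sigma\bar G(\C)\), and this vanishes by Lemma \ref{lem:bar}. In other words, for a single variable \(u\), the map \(1-2\eta_u\) is bijective on the kernel of \(G_*(B\{u\})\to G_*(B)\).

Take \(B=A\{z\}\) and \(x\in G_*(A\{z\})\). Put
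\[y=\langle(uz^{k-1})\rangle x\in G_*(A\{z,u\}).\]
The sequence \((uz^{k-1})\) is linear in \(u\). By additivity, \(y\) is killed by \(u\mapsto0\) and satisfies \(2\eta_uy=y\). Hence \(y=0\). Substituting \(u=z\) and using Proposition \ref{prop:Witt}(2), we get \(x=\ev_0x\). This proves the first claim.

By Lemma \ref{lem:HP}, any class in \(G_*(A\cO([0,1]))\) extends to a class \(x\) on a compact convex neighbourhood of the interval. For \(a\in[0,1]\), the class \(x-\ev_ax\) has zero germ at \(a\), by the first claim. By Lemma \ref{lem:HP} again, it vanishes on a small disc around \(a\). So \(a\mapsto\ev_ax\) is locally constant, and \(\ev_0x=\ev_1x\).
\end{proof}

\section{The pullback square and Grothendieck-Riemann-Roch}\label{sec:square}

\subsection{Algebras}

Regard the real simplex \(\Delta^n\) as a compact subset of its complexified affine span. For a localising invariant \(E\), put
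\[E^h(A)=|E(\cK A\cO(\Delta^\bullet))|.\]
If \(A\mapsto E(\cK A)\) is homotopy invariant, then \(E(\cK A)\to E^h(A)\) is an equivalence for locally multiplicative \(A\).

\begin{theorem}\label{thm:algebras}
Let \(A\) be a locally multiplicative algebra, or a connective algebra in \(\bN\) such that \(\pi_0A\) is locally multiplicative. Then
\[
\begin{tikzcd}
K(\cK A)\arrow{r}\arrow{d}&HC^-(\cK A)\arrow{d}\\
K^h(A)\arrow{r}&HP^h(A)
\end{tikzcd}
\]
is a pullback square. Moreover, there are natural equivalences \(HP^h(A)\simeq HP(\cK A)\) and \(K^h(A)\simeq\Ktop(\pi_0A)\).
\end{theorem}

\begin{proof}
The realisation of \(\cK A\cO(\Delta^\bullet)\) is a module over the realisation of the simplicial ring \(\Q[\Delta^\bullet]\) of polynomial functions, which is zero. Hence \(HC^h(A)=0\), and there is a fibre sequence
\begin{equation}\label{eq:fibre}
(\Kinf)^h(A)\to K^h(A)\to HP^h(A).
\end{equation}
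Both \(\Kinf\) and \(HP\) depend only on \(\pi_0\), and \(\cK\otimes\cO(\Delta^n)\) is flat. So we may replace \(A\) by \(\pi_0A\). By Theorem \ref{thm:homotopy} and Lemma \ref{lem:HP}, the outer terms of \eqref{eq:fibre} are \(\Kinf(\cK A)\) and \(HP(\cK A)\). In particular, the square induces an equivalence on horizontal fibres.

It follows from \eqref{eq:fibre} that \(K^h\) is homotopy invariant and excisive for linearly split extensions. So is \(\Ktop\). By Proposition \ref{prop:negative}, the natural map \(K^h(A)\to(\Ktop)^h(A)\simeq\Ktop(A)\) is bijective on \(\pi_n\) for \(n\le0\). Let \(PA\subset A\cO([0,1])\) be the ideal of functions vanishing at \(0\), and \(\Omega A\) the ideal of those vanishing at both endpoints. The algebra \(PA\) is contractible, and \(\Omega A\to PA\to A\) is a linearly split extension. So the comparison map in degree \(n>0\) for \(A\) is the comparison map in degree \(0\) for \(\Omega^nA\).
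\end{proof}

For a unital locally multiplicative algebra \(A\), for instance a Banach algebra, Theorems \ref{thm:HH} and \ref{thm:algebras} combine to give a fibre sequence
\[\Sigma HC^\bo(A^\s)\to K(\cK A)\to\Ktop(A).\]

\begin{remark}\label{rem:sharp}
Homotopy invariance of \(G\) fails on general bornological algebras. Otherwise we would have \(G(\C[z])\simeq G(\C)\), where \(\C[z]\) has the fine bornology. By Theorem \ref{thm:HH}, the Dennis trace \(K_1(\cK[z])\to HH_1^\bo(\C[z])=\C[z]\,dz\) would then be surjective. This map sends \(1+k(z)\) to \(d\log\det(1+k(z))\). The determinant is an entire function without zeros, bounded by \(\prod_n(1+(1+|z|)^N\rho(n))\) for some \(N\) and \(\rho\in\s\). It has order zero, so it is constant, and the map vanishes.
\end{remark}

\subsection{Derived analytic spaces}

In this subsection we take rapid decay, so that \(\bN=\bD(\C)^\rig\). We extend \(HH^\bo\) from derived dagger affinoids to qcqs spaces by right Kan extension. We define \(HC^{-,\bo}\) and \(HP^\bo\) as its homotopy fixed points and its Tate construction. For a compact Hausdorff space \(Z\), put \(KU(Z)=\Ktop(C(Z))\).

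\begin{theorem}\label{thm:main}
Let \(X\) be a qcqs derived dagger analytic space over \(\C\).
\begin{enumerate}
\item There is a natural \(S^1\)-equivariant equivalence \(THH^\an(X)\simeq HH^\bo(X)\).
\item The Chern character is the projection to the last factor in a natural equivalence
\[K^\an(X)\simeq KU(|X|)\times_{HP^\bo(X)}HC^{-,\bo}(X).\]
\item Let \(f\colon X\to Y\) be a morphism of such spaces for which \(f_*\colon\Nuc(X)\to\Nuc(Y)\) is strongly continuous. Then there are compatible pushforward maps on \(KU\), \(HP^\bo\) and \(HC^{-,\bo}\) whose fibre product is \(f_!\colon K^\an(X)\to K^\an(Y)\).
\end{enumerate}
\end{theorem}

\begin{proof}
By Example \ref{ex:germs}, \(\cO(\Delta^n)\) lies in \(\bN\). Put \(E^h(X)=|E^\cont(\Mod_{\cO(\Delta^\bullet)}(\Nuc(X)))|\), and consider the square
\begin{equation}\label{eq:global}
\begin{tikzcd}
K^\an(X)\arrow{r}{\mathrm{ch}}\arrow{d}&TC^{-,\an}(X)\arrow{d}\\
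K^h(X)\arrow{r}&TP^h(X).
\end{tikzcd}
\end{equation}
Suppose that \(X=\mathsf{Spec}(A)\) is affinoid. Then (1) is Theorem \ref{thm:HH}. By Theorem \ref{thm:rig} and Proposition \ref{prop:Morita}, the square \eqref{eq:global} is that of Theorem \ref{thm:algebras}. So it is a pullback, \(TP^\an(X)\simeq TP^h(X)\), and \(K^h(X)\simeq\Ktop(\pi_0A)\). For a commutative Banach algebra, the Gelfand transform is an equivalence on topological \(K\)-theory \cite{Ta}. The space \(|X|\) is the limit of the Gelfand spectra of the Banach subalgebras of \(\pi_0A\), and \(KU\) takes such limits to colimits. Hence \(\Ktop(\pi_0A)\simeq KU(|X|)\).

Now let \(X=U\cup U'\) be a union of quasi-compact open subspaces. By \cite[Sections 7.2 and 7.3]{KM}, the restrictions \(\Nuc(X)\to\Nuc(U)\) and \(\Nuc(U')\to\Nuc(U\cap U')\) are strongly continuous \(\bN\)-linear localisations with equivalent kernels. This remains true for modules over \(\cO(\Delta^n)\). So all the functors \(E^\an\) and \(E^h\) satisfy Mayer-Vietoris. So does \(KU(|X|)\), because \(|U|\) and \(|U'|\) form a closed cover of \(|X|\) with intersection \(|U\cap U'|\); see \cite[Section 4.3]{KM}. Thus all these functors are sheaves on qcqs spaces, and are determined by their restrictions to affinoids. This proves (1) and (2).

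For (3), the functor \(f_*\) is \(\bN\)-linear by \cite[Section 7.2]{KM}. Its right adjoint preserves colimits by hypothesis, and is \(\bN\)-linear because \(\bN\) is rigid. So \(f_*\) induces strongly continuous functors on modules over \(\cO(\Delta^\bullet)\), and hence a morphism of the squares \eqref{eq:global}.
\end{proof}

The pushforward on \(KU\) in (3) is the one constructed in the proof. We do not compare it here with the Gysin map of differential topology.

\subsection{Complex manifolds}

We again allow either decay class. For a complex manifold \(M\), put
\[K^\s(M)=\varprojlim_ZK^\cont(\Mod_{\cO(Z)}(\bN)),\]
where \(Z\) runs through the compact subsets of \(M\) that have a basis of Stein neighbourhoods. The \emph{Deligne \(K\)-theory} of \(M\) is the fibre product
\[K^{\mathrm{Del}}(M)=KU(M)\times_{\prod_{p\in\Z}R\Gamma(M,\Omega^\bullet)[2p]}\prod_{p\in\Z}R\Gamma(M,\Omega^{\ge p})[2p].\]
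Here \(KU(M)\) is the cohomology of \(M\) with coefficients in \(KU\), and the Chern character is normalised so that \(\pi_{2p}KU\) maps onto \((2\pi i)^p\Z\).

\begin{corollary}\label{cor:Deligne}
For both decay classes, there is a natural equivalence \(K^\s(M)\simeq K^{\mathrm{Del}}(M)\). In particular, \(K_{2p-1}(\cK)\cong\C/(2\pi i)^p\Z\) and \(K_{2p}(\cK)=0\) for \(p\ge1\), and \(K_n(\cK)\cong\pi_nKU\) for \(n\le0\).
\end{corollary}

\begin{proof}
Let \(Z\) be as above. The algebra \(\cO(Z)\) is locally multiplicative, has Gelfand spectrum \(Z\), and lies in \(\bN\). By Cartan's Theorems A and B, it has a resolution by finite free modules over \(\cO(Z)\otimes\cO(Z)=\cO(Z\times Z)\), and its Hochschild homology can be computed locally along the diagonal. So the Hochschild-Kostant-Rosenberg map \(HH^\bo(\cO(Z))\to(\Omega^\bullet(Z),0,d)\) is an equivalence of mixed complexes. Proposition \ref{prop:Morita} and Theorems \ref{thm:HH} and \ref{thm:algebras} now give
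\[K^\cont(\Mod_{\cO(Z)}(\bN))\simeq KU(Z)\times_{\prod_p\Omega^\bullet(Z)[2p]}\prod_p\Omega^{\ge p}(Z)[2p].\]
The products are finite in each degree. Each of the three terms is the spectrum of sections over \(Z\) of a sheaf on \(M\). The sets \(Z\) are closed under intersection and their interiors cover \(M\), so the limit over \(Z\) computes global sections.

It remains to identify the map from \(KU\) to \(\prod_p\Omega^\bullet[2p]\simeq\prod_p\C[2p]\). It is a map of constant sheaves that is compatible with pullback from a point, so it suffices to treat the point. As the target is rational, the map is then determined by its effect on homotopy groups. On \(\pi_0\), it sends \(1\) to \(1\). For \(E=K^h\) or \(E=HP^h\), consider the composite
\[E_{2p}(\C)\xrightarrow{\cup z}E_{2p+1}\bigl((z-1)\cO(S^1)\bigr)\xrightarrow{z=e^{2\pi it}}E_{2p+1}(\Omega\C)\cong E_{2p+2}(\C).\]
These composites commute with the Chern character. For \(K^h\), the first map is a split injection between infinite cyclic groups by \eqref{eq:Bass}, and the second is bijective since the two algebras have the same Gelfand spectrum. So the composite is bijective. For \(HP^h\), the first map is multiplication by \(dz/z\) and the rest is integration over the circle, so the composite is \(\pm2\pi i\). By induction in both directions, a generator of \(\pi_{2p}KU\) maps to \(\pm(2\pi i)^p\). The signs do not affect the fibre product.

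The last claim is the case where \(M\) is a point, together with Proposition \ref{prop:Morita}.
\end{proof}

For a compact K\"ahler manifold \(M\), it follows that a class in \(KU^0(M)\) lifts to \(K_0^\s(M)\) precisely when each component of its Chern character is a Hodge class.

\end{document}
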